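\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\e}{\epsilon}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\prob}{\mathbf{Pr}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\Large Sparsification by sketching without shared randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the cost of cut sparsification by sketching when the vertices of the graph have no random bits in common. If each vertex sends one message to a referee, then $n^{1/2\pm o(1)}$ bits per vertex are necessary and sufficient. The lower bound holds already for finding a spanning tree, so the $\tilde O(\sqrt n)$-bit protocol of Holm et al.\ [FOCS'19] is essentially optimal. The best published lower bound was $\Omega(\log^3 n)$. The values of the cuts turn out to be polynomially cheaper than their edges: $\tilde O(n^{1/3})$ bits per vertex suffice to approximate all cuts, and hence to decide connectivity. Without any randomness, we show that connectivity needs $\Omega(\sqrt n)$ bits per vertex, improving a recent $\Omega(n^{1/3})$ bound. We also give a deterministic single-pass algorithm that approximates all cuts after $O(n^2)$ edge insertions and deletions in $\tilde O(n^{9/5})$ space.
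\end{abstract}

\section{Introduction}

This paper is about the role of randomness in graph sparsification by sketching. Bencz\'ur and Karger \cite{BK96} showed that every graph on $n$ vertices has a weighted subgraph with $\tilde O(n/\e^2)$ edges that preserves all cuts to within $1\pm\e$. Building on the connectivity sketch of Ahn, Guha and McGregor \cite{AGM12a}, Goel, Kapralov and Post \cite{GKP12} and Ahn, Guha and McGregor \cite{AGM12b} found such a subgraph in one pass over a stream of edge insertions and deletions. Spectral sparsifiers followed in \cite{KLM14}. In these algorithms each vertex compresses its own neighborhood to $\tilde O(1/\e^2)$ bits, and the sparsifier is recovered from the $n$ compressed neighborhoods.

All of them need the two endpoints of an edge to treat it alike, so that the edge cancels when their sketches are added. In \cite{GKP12}, for example, every vertex has its own independent hash function for sampling, but each endpoint of an edge must evaluate the function of the other. The price of giving up this coordination is measured in the \emph{distributed sketching} model \cite{BMN11,BMRT14}. Here every vertex knows its neighbors and sends one message to a referee, who must produce the answer. The cost is the length of the longest message.

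With shared random bits, spanning forest and connectivity both cost $\Theta(\log^3 n)$ bits \cite{AGM12a,NY19,Yu21}. With private random bits, Holm, King, Thorup, Zamir and Zwick \cite{HKT19} found a spanning forest using $O(\sqrt n\log n)$ bits, and nothing better was known for connectivity. Holm and Lolck \cite{HL26} record as open whether the $\Omega(\log^3 n)$ lower bound can be strengthened at all in this setting. For deterministic connectivity, Robinson and Tan \cite{RT26} recently proved a lower bound of $\Omega(n^{1/3})$, and the best upper bound is $n/3+O(\log n)$ \cite{HL26}.

\paragraph{Our results:} Our main result settles the exponent for sparsifiers and spanning forests with private randomness.

\begin{theorem}\label{thm:main}
Suppose that the vertices have only private randomness.
\begin{enumerate}
\item[(a)] Messages of $\tilde O(\sqrt n/\e)$ bits suffice for the referee to find an $\e$-sparsifier with $O(n/\e^2)$ edges, with high probability and in polynomial time.
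\item[(b)] Every protocol that finds a spanning tree of each connected graph with probability at least $2/3$ uses messages of at least $\sqrt n/2^{O(\sqrt{\log n})}$ bits. The same therefore holds for $\e$-sparsifiers, for every $\e<1$.
\end{enumerate}
\end{theorem}

A sparsifier both tells us the values of the cuts and exhibits edges that cross them. Only the second task needs $\sqrt n$ bits.

\begin{theorem}\label{thm:values}
With private randomness, messages of $\tilde O(n^{1/3}/\e^{5/3})$ bits suffice for the referee to estimate all cuts simultaneously to within $1\pm\e$, with high probability. In particular, $\tilde O(n^{1/3})$ bits suffice to find the connected components.
\end{theorem}

Thus deciding connectivity is polynomially easier than finding a spanning forest, although the two problems have the same cost with shared randomness. Private randomness is essential for this saving.

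\begin{theorem}\label{thm:det}
Every deterministic protocol for connectivity uses messages of $\Omega(\sqrt n)$ bits.
\end{theorem}

The sketch behind Theorem~\ref{thm:values} has a deterministic linear part, which can also be used in the streaming model of \cite{GKP12}.

\begin{theorem}\label{thm:stream}
There is a deterministic single-pass algorithm that processes $m$ edge insertions and deletions in $\tilde O(nm^{2/5}/\e^{6/5})$ space and can then estimate any cut of the final graph to within $1\pm\e$.
\end{theorem}

For $m=O(n^2)$ and constant $\e$ this is $\tilde O(n^{9/5})$. A deterministic algorithm that outputs a spanning forest needs $\Omega(n^2)$ bits on such streams, because repeatedly deleting the reported forest recovers the whole graph from its memory.

The decoders in Theorems~\ref{thm:values} and~\ref{thm:stream} use exhaustive search, and we do not bound their running time. We also do not prove that the exponents in Theorems~\ref{thm:values}--\ref{thm:stream} are optimal.

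Our protocols follow \cite{HKT19} in letting each vertex send $k$ random incident edges together with a fixed linear sketch. We show that the sampled edges give every cut up to a factor $1\pm\e$ and an additive error of $\tilde O(n/k)$. Listing the edges of a cut of size $t$ takes $\tilde O(t)$ bits per vertex by sparse recovery. We show that estimating their number takes only $\tilde O(\sqrt t)$ bits, because vertex sketches of dimension $d$ yield about $d^2$ measurements of every cut. Square-root savings of a similar flavor occur in deterministic fault-tolerant labeling \cite{LPS25}. Parter and Tzalik \cite{PT26} recently gave deterministic fault-tolerant connectivity oracles of subquadratic size, and an $\tilde\Omega(n^{3/2})$ lower bound for them. This is the closest work to Theorem~\ref{thm:stream}. There the preprocessing sees the whole graph.

The lower bounds start from an idea of Nelson and Yu \cite{NY19}: a small set of vertices cannot say much about each of many neighbors. Their graphs hide the important edges of a vertex among edges to leaves, which a private hash function defeats. We instead surround the important edges with random subgraphs chosen by a Nash equilibrium, so that rerunning the protocol with new coins gives almost no new information. We then extract many edges from many runs, in the spirit of \cite{KNP17,GGMW20}. Theorem~\ref{thm:det} uses the shattering argument of \cite{RT26}. We add a way for all vertices to share the neighbors that hide their edges.

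\paragraph{Organization:} Section~\ref{sec:prelim} has the preliminaries. Section~\ref{sec:upper} proves Theorems~\ref{thm:main}(a) and~\ref{thm:values}. Section~\ref{sec:lower}, which can be read on its own, proves Theorem~\ref{thm:main}(b). Section~\ref{sec:det} treats the deterministic case.

\section{Sparsification preliminaries}\label{sec:prelim}

The input $G=(V,E)$ is a simple unweighted graph with $V=[n]$, and $N(v)$ is the neighborhood of $v$. For a possibly weighted graph $H$ and $S\subseteq V$, we write $H(S)$ for the weight of the cut $(S,V\sm S)$. An \emph{$\e$-sparsifier} of $G$ is a weighted subgraph $H$ with $H(S)=(1\pm\e)G(S)$ for all $S$. Logarithms are binary unless written $\ln$, $\tilde O$ hides powers of $\log n$, and ``whp'' means with probability $1-1/\mathrm{poly}(n)$. We assume throughout that $n$ is large.

\begin{definition}
An \emph{$s$-bit private-coin protocol} specifies a distribution on $\{0,1\}^s$ for every vertex $v$ and every $N\subseteq V\sm\{v\}$. A fresh sample from it is \emph{a message of $v$ for $N$}. On input $G$ the referee receives independent messages of the vertices $v$ for $N(v)$, and may use coins of its own.
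\end{definition}

The \emph{edge-connectivity} $c_e$ of an edge $e$ is the least size of a cut containing it. We use two sparsification theorems.

\begin{theorem}[\cite{FHHP11}]\label{thm:fhhp}
There is $\rho=O(\log^2 n/\e^2)$ such that keeping each edge $e$ independently with probability $p_e\ge\min\{1,\rho/c_e\}$, and giving it weight $1/p_e$, produces an $\e$-sparsifier whp.
\end{theorem}

\begin{theorem}[\cite{BSS12}]\label{thm:bss}
Every weighted graph has an $\e$-sparsifier with $O(n/\e^2)$ edges, which can be found in deterministic polynomial time.
\end{theorem}

We write $\ent$ and $\I$ for entropy and mutual information in bits, and identify sets with their indicator vectors. Two standard facts are used repeatedly. If $A_1,\dots,A_k$ are independent given $Z$, then
\begin{equation}\label{eq:super}
\sum_i \I(A_i;M\mid Z)\le \I(A_1,\dots,A_k;M\mid Z)\le \ent(M).
\end{equation}
If $C$ is independent of $(Z,Z')$ given $X$, then
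\begin{equation}\label{eq:drop}
\I(X;C\mid Z,Z')=\ent(C\mid Z,Z')-\ent(C\mid X)\le \I(X;C\mid Z).
\end{equation}

A family $\mathcal F\subseteq[q]^W$ \emph{shatters} $U\subseteq W$ if every map $U\to[q]$ is the restriction of a member of $\mathcal F$.

\begin{theorem}[\cite{Paj85}]\label{thm:pajor}
A family $\mathcal F$ of subsets of $W$ shatters at least $|\mathcal F|$ subsets of $W$.
\end{theorem}

\begin{theorem}[\cite{KM78}]\label{thm:km}
If $\mathcal F\subseteq[q]^W$ shatters no set of size $d$, then $|\mathcal F|\le\sum_{i<d}\binom{|W|}{i}(q-1)^{|W|-i}$.
\end{theorem}

\section{Sparsification with private randomness}\label{sec:upper}

We may assume that $1/n\le\e\le1/100$ in Theorems~\ref{thm:main}(a) and~\ref{thm:values}, and it is enough to achieve error $O(\e)$.

\subsection{Estimating large cuts}

Let each vertex $v$ send its degree and a list that contains each incident edge independently with probability $\min\{1,k/\deg(v)\}$. For $k\ge\log^2 n$ all lists have at most $2k$ entries whp, and we truncate them at that length. For an edge $e$, let $d_e$ be the smaller degree of its endpoints. The referee keeps $e$ if the endpoint of smaller degree listed it, breaking ties by name, and gives it weight $1/p_e$, where $p_e=\min\{1,k/d_e\}$. We call the resulting graph a \emph{$k$-sample}. Its edges are kept independently.

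Theorem~\ref{thm:fhhp} does not apply to a $k$-sample, because $c_e$ can be far smaller than $d_e$. This happens for few edges. As in \cite{KT19}, the reason is that in a simple graph a set with small boundary that contains a vertex of high degree must be large.

\begin{lemma}\label{lm:weak}
For $\theta\le1/8$, at most $O(\theta n\log n)$ edges satisfy $c_e<\theta d_e$.
\end{lemma}

\begin{proof}
Fix a power of two $d$, and consider such edges with $d\le d_e<2d$. They have $c_e<\lambda$, where $\lambda=2\theta d$. Take a Gomory--Hu tree of $G$ \cite{GH61}. Each tree edge defines a cut of $G$, and every pair of vertices has a minimum cut defined by an edge on its tree path. Let $Q$ be a minimal set of tree edges with cuts of size less than $\lambda$ whose removal separates the endpoints of all edges under consideration. We may assume $Q\neq\emptyset$.

Removing $Q$ leaves $|Q|+1$ pieces. Each contains a vertex of degree at least $d$, since otherwise an edge of $Q$ incident to that piece could be restored. At least half of the pieces are incident to at most two edges of $Q$. Fewer than $2\lambda\le d/2$ edges of $G$ leave such a piece, so it has at least $d/2$ vertices. Hence $|Q|\le4n/d$, and there are at most $|Q|\lambda\le8\theta n$ edges under consideration. Summing over $d$ proves the lemma.
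\end{proof}

\begin{lemma}\label{lm:sample}
Let $\e\le1/2$, let $\rho\ge\log^2 n$ be as in Theorem~\ref{thm:fhhp}, and let $k\ge8\rho$. There is $r=O(n\log^3 n/(\e^2k))$ such that whp a $k$-sample $H$ satisfies
\[
|H(S)-G(S)|\le\e\, G(S)+r\qquad\text{for all }S\subseteq V.
\]
\end{lemma}

\begin{proof}
Let $F$ be the set of edges with $c_e<(\rho/k)d_e$. Let $H^*$ consist of $F$ with unit weights and the edges of $H$ outside $F$. By Theorem~\ref{thm:fhhp}, $H^*$ is an $\e$-sparsifier whp. The weight of $F$ in $H$ is a sum of independent terms, each at most $\max\{1,n/k\}$, and has mean $|F|$. If $k\ge n$ then $H=G$. Otherwise this weight is at most $2|F|+O(n\log n/k)$ whp by a Chernoff bound. Lemma~\ref{lm:weak} now gives $|H(S)-H^*(S)|\le r$ for all $S$.
\end{proof}

\subsection{Recovering the edges}

Orient all pairs of vertices arbitrarily. As in \cite{AGM12a,GKP12}, the sum of the signed incidence vectors of the vertices in $S$ is supported on the cut of $S$. Let every vertex apply a fixed Vandermonde matrix with $2t$ rows, over a prime field with between $n^2$ and $2n^2$ elements, to its incidence vector. This takes $O(t\log n)$ bits. By Reed--Solomon decoding, the referee can then list the edges of any cut that is known to have size at most $t$.

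\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $k=\sqrt n/\e$ and $\lambda=\rho n/k$. The vertices send two independent $k$-samples $H$ and $H'$. Apply Lemma~\ref{lm:sample} to $H$ with accuracy $1/2$, which gives $r=\tilde O(\sqrt n)$. The vertices also send the Vandermonde sketch for $t=4\lambda+4r=\tilde O(\sqrt n/\e)$.

For each pair of vertices the referee finds a minimum cut $S$ separating them in $H$. If $H(S)\le2\lambda+r$, then $G(S)\le t$, and the referee lists the edges of this cut. Every edge with $c_e<\lambda$ is listed in this way. The referee takes the listed edges with weight $1$ and all other edges with their weights in $H'$. The list is independent of $H'$, and an unlisted edge has $k/d_e\ge k/n\ge\rho/c_e$. By Theorem~\ref{thm:fhhp} the result is an $\e$-sparsifier whp. Theorem~\ref{thm:bss} reduces its size.
\end{proof}

\subsection{Estimating small cuts}

Fix vectors $a_v\in\{0,\pm1\}^d$ for $v\in V$, and let each vertex $u$ send $y_u=\sum_{v\in N(u)}a_v$. For a set $C$ of ordered pairs define the $d\times d$ matrix
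\[
\sigma(C)=\sum_{(u,v)\in C}\left(a_ua_v^T-a_va_u^T\right).
\]
If $C\subseteq S\times(V\sm S)$ is the cut of $S$ in $G$, then the edges inside $S$ cancel and
\begin{equation}\label{eq:sigma}
\sigma(C)=\sum_{u\in S}\left(a_uy_u^T-y_ua_u^T\right).
\end{equation}
This matrix need not determine $C$ when $|C|\ll d^2$, since a star is measured only $d$ times. We show that it determines the edges away from the centers of large stars, and approximately the number of the others.

\begin{theorem}[Kashin, Garnaev and Gluskin; see \cite{BDDW08}]\label{thm:kashin}
For every $q\ge1$ there is a $\{0,\pm1\}$ matrix with $n$ columns and $O(q\log n)$ rows such that $\|x\|_2\le\|x\|_1/\sqrt q$ for all real $x$ in its kernel.
\end{theorem}

\begin{lemma}\label{lm:small}
Let $\e\le1/100$ and $t\ge1/\e^2$. There are vectors $a_v$ of dimension $\tilde O(\sqrt t/\e)$ with the following property. For every $S$ and all $C,C'\subseteq S\times(V\sm S)$ of size at most $t$, if $\sigma(C)=\sigma(C')$ then $|C'|=(1\pm20\e)|C|$.
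\end{lemma}

\begin{proof}
Let $D=\lceil\sqrt t/\e\rceil$, $h=\lceil4\e\sqrt t\rceil\le D$ and $b=\lceil c_0D\log n\rceil$ for a large constant $c_0$. Let $P$ and $Q$ be independent uniformly random $0/1$ matrices of size $n\times(b+h)$. Let $\Phi$ be the matrix of Theorem~\ref{thm:kashin} for $q=h/\e^2$. The vector $a_v$ consists of the number $1$, row $v$ of $P$, row $v$ of $Q$, and column $v$ of $\Phi$.

Suppose $\sigma(C)=\sigma(C')$. Let $\Delta$ be the adjacency matrix of the undirected graph $C\triangle C'$, which has at most $2t$ edges. Let $B$ be the set of its vertices of degree more than $D$, so that $|B|\le h$. Let $\Delta_0$ be $\Delta$ with the rows and columns in $B$ set to zero. One block of $\sigma$ gives $P^T\Delta Q=0$ over $\mathbb F_2$.

\medskip\noindent\emph{Step 1: for a suitable choice of $P$ and $Q$, this always implies $\Delta_0=0$.}
We work over $\mathbb F_2$. Fix $B$ and a candidate $\Delta_0$ of rank $\nu\ge1$, and put $\mu=\min\{\nu,b\}$. Condition on the rows of $P$ and $Q$ indexed by $B$. Choose $(b+h)\times b$ matrices $\Pi,\Pi'$ of rank $b$ such that these rows vanish in $P\Pi$ and $Q\Pi'$. The other rows of $P\Pi$ and $Q\Pi'$ are independent and uniform. Whatever the rest of $\Delta$ is, $P^T\Delta Q=0$ implies
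\[
(P\Pi)^T\Delta_0\,(Q\Pi')=0.
\]
By a rank factorization of $\Delta_0$, the left side is distributed as $A_1^TA_2$ for independent uniform $\nu\times b$ matrices $A_1,A_2$. The rank of $A_2$ is below $\mu/2$ with probability at most $2^{\mu-\mu b/4}$. Otherwise the product vanishes with probability at most $2^{-\mu b/2}$. The total is $2^{-\Omega(\mu b)}$.

We count the candidates as in \cite{GRW18}. A symmetric matrix of rank $\nu$ is determined by the positions and contents of $\nu$ rows that span its row space, and each row of $\Delta_0$ has at most $D$ ones. For $\nu\le b$ this gives $n^{O(\mu D)}$ pairs $(B,\Delta_0)$. For $\nu>b$ there are at most $n^{O(h+t)}\le n^{O(\mu D)}$ pairs, since $t\le D^2$. For large $c_0$, a union bound gives the required $P$ and $Q$.

\medskip\noindent\emph{Step 2: the edges that touch $B$ are counted.}
If $A\subseteq B$ and $\Phi x=0$, then $|\langle\one_A,x\rangle|\le\sqrt h\,\|x\|_2\le\e\|x\|_1$. By linear programming duality, the row space of $\Phi$ contains a vector within $\e$ of $\one_A$ in every coordinate. Let $f$ and $g$ be such vectors for $B\cap S$ and $B\sm S$, and put
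\[
\omega(u,v)=(f_u-f_v)+(g_v-g_u)-(f_ug_v-f_vg_u).
\]
The sum of $\omega$ over $C$ is a linear function of $\sigma(C)$. Hence $\omega$ has the same sum over $C\sm C'$ as over $C'\sm C$. For $u\in S$ and $v\notin S$, the value $\omega(u,v)$ is within $8\e$ of $\one_B(u)+\one_B(v)-\one_B(u)\one_B(v)$. By Step 1 this expression equals $1$ on $C\triangle C'$. So $|C\sm C'|$ and $|C'\sm C|$ agree to within a factor $(1+8\e)/(1-8\e)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
The vertices send a $k$-sample $H$ for $k=n^{1/3}/\e^{5/3}+8\rho$. With $r$ as in Lemma~\ref{lm:sample}, they also send the vectors $y_u$ of Lemma~\ref{lm:small} for $t=\max\{2r/\e,1/\e^2\}=\tilde O(n^{2/3}/\e^{4/3})$. Both parts have $\tilde O(n^{1/3}/\e^{5/3})$ bits.

If $H(S)\ge r/\e$, then $H(S)=(1\pm3\e)G(S)$ and the referee reports $H(S)$. Otherwise $G(S)\le t$. The referee then computes the matrix \eqref{eq:sigma}, finds any $C'\subseteq S\times(V\sm S)$ of size at most $t$ with this matrix, and reports $|C'|$. An estimate is zero exactly when the cut is empty, so the estimates determine the components.
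\end{proof}

\section{The lower bound for private randomness}\label{sec:lower}

Fix an $s$-bit private-coin protocol that finds a spanning tree with probability at least $2/3$. We first describe the plan. Our graphs have a left and a right part, and all edges between them are incident to one vertex $u$ on the left. The referee must name one of these edges. We draw one random set $X$, of size somewhat larger than $s$, and run the protocol many times with different subsets of $X$ as neighbors of $u$. The runs name many different elements of $X$, so they reveal a lot about $X$.

On the other hand, with about $s^2$ vertices we can build the two parts so that a run tells us almost nothing beyond two auxiliary collections of messages. These collections are sampled only once, and they reveal little about $X$. This is the step that fails with shared randomness, where every run can use a new hash function.

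\subsection{Hiding one player among many}

Consider $g$ players. Player $l$ has a finite set of \emph{strategies}, each of which is a distribution for a finite-valued pair $(V_l,Z_l)$. The players draw their pairs independently. A string $M$ of $b$ bits is then drawn from a distribution that depends only on $(V_1,\dots,V_g)$.

\begin{lemma}\label{lm:nash}
There are mixed strategies and numbers $\eta_l\ge0$ with $\sum_l\eta_l\le b$ such that the following holds for every $l$. Let the other players follow their mixed strategies independently, and let $Z_{-l}$ consist of the strategies they chose and their variables $Z_{l'}$. Then for \emph{every} strategy of player $l$,
\[
\I(V_l;M,Z_{-l}\mid Z_l)\le\eta_l.
\]
\end{lemma}

\begin{proof}
For a profile of pure strategies, pay player $l$ the amount $\I(V_l;M\mid Z_1,\dots,Z_g)$. The $V_l$ are independent given all the $Z_l$, so by \eqref{eq:super} the payments sum to at most $b$. Take a mixed Nash equilibrium of this finite game \cite{Nas51}, and let $\eta_l$ be the expected payment to $l$. Since $Z_{-l}$ is independent of $(V_l,Z_l)$, the quantity in the lemma is the expected payment to $l$ after a deviation. It is therefore at most $\eta_l$.
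\end{proof}

\subsection{The hard graphs}

We use the parameters
\begin{gather*}
L=\sqrt{\ln n},\qquad \beta=1/L,\qquad \gamma=e^{-L},\qquad \alpha=\beta\gamma,\qquad \ell=\frac{5\log n}{L},\qquad \Lambda=2^{100(\ell+1)},\\
\tau=\frac{200\Lambda}{\gamma},\qquad \kappa=\frac{\beta}{1000\tau^2},\qquad \eta=\frac{\kappa}{20},\qquad h=\left\lceil\frac{1000s}{\kappa^2}\right\rceil,\qquad g=\left\lceil\frac{10s}{\eta}\right\rceil.
\end{gather*}
Here $\kappa=2^{-O(\sqrt{\log n})}$ and $hg=O(s^2/\kappa^3)$. To prove Theorem~\ref{thm:main}(b), it is enough to derive a contradiction from $n\ge3hg+3$.

Assign the following roles to distinct vertices uniformly at random: a vertex $u$, two \emph{roots} $o_L$ and $o_R$, a set of $hg$ \emph{decoys}, and $g$ \emph{blocks} $(W_l,A_l)$ with $|W_l|=|A_l|=h$. Write $W=W_1$ and $A=A_1$. Put each vertex of $W$ into a set $P$ independently with probability $\eta$. Let $W'=W\sm P$, and let $U$ be a uniformly random subset of $W'$.

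\paragraph{The left game.} The players are the blocks. A strategy of block $l$ declares each pair in $(\{u\}\cup A_l)\times W_l$ to be an edge, a non-edge, or an edge with independent probability $1/2$. All vertices of the block are also adjacent to $o_L$. The variable $V_l$ is the set of neighbors of $u$ in $W_l$, and $Z_l$ consists of messages of the vertices in $W_l\cup A_l$. The string $M$ is a message of $u$ for $\{o_L\}\cup\bigcup_lV_l$, so $b=s$.

\paragraph{The right games.} There is one game for each $J\subseteq W'$. The players are the decoys together with $u$. A strategy of player $w$ is a set $U_w\subseteq W'$, from which it draws a uniformly random subset $X_w$. We let $V_w=X_w\cap J$. The variable $Z_w$ consists of $X_w\sm J$ and a message of $w$ for $X_w\cup\{o_R\}$. The string $M$ consists of a message of each $j\in J$ for $\{o_R\}\cup\{w:j\in V_w\}$, so $b\le hs$.

\medskip
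Apply Lemma~\ref{lm:nash} to every game, choosing the equilibrium by a rule that ignores which block is the first and which player of a right game is $u$. Call $J$ \emph{good} if $\eta_u\le\eta$ in the right game for $J$.

\paragraph{The auxiliary graph.} For $K\subseteq W$, consider a uniformly random bipartite graph between $\{u\}\cup A$ and $K$, with all these vertices also adjacent to $o_L$. This graph is used only in the analysis. For $j\in K$, let $\xi_j\in\{0,1\}^{h+1}$ describe the random edges at $j$, and let $X_j$ be the bit of $\xi_j$ for the pair $(u,j)$. Let $Z$ consist of messages of the vertices in $A\cup K$. Define
\[
\delta(K)=\sum_{j\in K\cap U}\I\left(X_j;Z\mid\xi_{(K\cap U)\sm\{j\}}\right).
\]
From now on $K$ contains each element of $U\cup P$ independently with probability $\alpha$. The purpose of $P$ is to make $\delta(K)$ small: the vertices cannot tell $j$ from the members of $K\cap P$, whose edges stay unknown.

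\begin{lemma}\label{lm:setup}
The roles and the sets $P$ and $U$ can be fixed so that
\begin{enumerate}
\item[(i)] $\eta_1\le\eta$ in the left game;
\item[(ii)] every subset of $U$ has the form $J\cap U$ for a good $J$;
\item[(iii)] $|P|\le10\eta h$ and $|U|\ge h/4$;
\item[(iv)] $\expect_K[\delta(K)]\le20s/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that each of the five conditions fails with probability at most $1/10$. For the two in (iii) this follows from the Markov and Chernoff bounds. The first block is a uniformly random player of the left game, so $\expect[\eta_1]\le s/g\le\eta/10$, which handles (i). In the same way, the expected fraction of subsets of $W'$ that are not good is at most $hs/(hg\eta)\le1/10$. By Theorem~\ref{thm:pajor}, the fraction of subsets of $W'$ not shattered by the good sets is no larger. The family of good sets does not depend on $U$, so this handles (ii).

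For (iv), let $Z^*$ be $Z$ together with a message of $u$ in the auxiliary graph. It has at most $(2h+1)s$ bits. For $j\in K$ put $x_j=\I(\xi_j;Z^*\mid\xi_{(K\cap U)\sm\{j\}})$. By \eqref{eq:super}, $\sum_{j\in K\cap P}x_j\le(2h+1)s$. Given the roles and $K$, each $j\in K$ lies in $P$ independently with probability at least $\eta$, and $x_j$ does not depend on whether $j$ does. Hence
\[
\expect\Big[\sum_{j\in K}x_j\Big]\le(2h+1)s/\eta.
\]
By \eqref{eq:super} again, $x_j$ is at least the sum of the corresponding quantities for the $h+1$ bits of $\xi_j$. Since $u$ is a uniformly random member of $\{u\}\cup A$, we get $\expect[\delta(K)]\le2s/\eta$. Markov's inequality completes the proof.
\end{proof}

Fix such a choice. For $Y\subseteq F\subseteq U\cup P$ we define a random graph $G(F,Y)$ as follows.
\begin{itemize}
\item The \emph{left part} consists of $u$, $o_L$, $A$, $P$ and blocks $2,\dots,g$. The \emph{right part} consists of all other vertices. Each root is adjacent to all other vertices of its part.
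\item Blocks $2,\dots,g$ draw their edges from the equilibrium of the left game.
\item Let $J$ be a good set with $J\cap U=F\cap U$, fixed as a function of $F$. Each decoy $w$ draws $X_w$ from the equilibrium of the right game for $J$, and is joined to $X_w$.
\item The vertex $u$ is joined to $Y$.
\end{itemize}
The only edges between the two parts join $u$ to $Y\cap U$. The \emph{answer} of a run of the protocol on this graph is the least $j\in F\cap U$ such that the referee outputs the edge $(u,j)$, or $\bot$ if there is none. If $Y\cap U\ne\emptyset$, the graph is connected and the answer lies in $Y$ with probability at least $2/3$.

\subsection{Running the protocol many times}

For $R\subseteq U$, an \emph{$R$-query} is the following experiment. Let $X$ be a uniformly random subset of $U\cup P$. Independently, let $F$ contain each element of $R\cup P$ with independent probability $\gamma$. Run the protocol on $G(F,X\cap F)$.

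We discard an element once it has been a likely answer often enough. Let $m=\lfloor|U|/2\rfloor$. For $i=1,\dots,m$, define
\[
R_i=\Big\{j\in U:\sum_{i'<i}p_{i'}(j)<1\Big\},\qquad p_i(j)=\prob[\text{an $R_i$-query has answer }j].
\]
These sets are not random. They satisfy $U=R_1\supseteq\dots\supseteq R_m$, and
\begin{equation}\label{eq:load}
\sum_{i\le m}p_i(j)\le2\qquad\text{for all }j\in U.
\end{equation}
Each $p_i$ has total mass at most $1$, so $|R_i|\ge|U|/2$. In an $R_i$-query the set $X\cap F\cap U$ is therefore empty with probability at most $e^{-\gamma|U|/4}\le0.01$, and the answer lies in $X$ with probability at least $0.65$.

We now perform all $m$ queries with the same $X$. Draw $X$ and $K$ independently. For each $i$, let $F_i$ contain $K\cap(R_i\cup P)$, and each other element of $R_i\cup P$ with independent probability $(\gamma-\alpha)/(1-\alpha)$. Let $c_i$ be the answer of a run on $G(F_i,X\cap F_i)$. Apart from $X$ and $K$, all randomness is fresh in each run.

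Taken alone, run $i$ is an $R_i$-query. Given $(X,F_i,c_i)$, each element of $F_i$ lies in $K$ independently with probability $\alpha/\gamma=\beta$. Let $t_j$ be the number of runs with answer $j$, and let $I_j$ be the mutual information between $X_j$ and $t_j$ for the given value of $K$. We bound
\[
\mathcal I=\expect_K\Big[\sum_{j\in K\cap U}I_j\Big]
\]
from both sides.

\subsection{The runs reveal little}

\begin{lemma}\label{lm:little}
$\mathcal I<\kappa h$.
\end{lemma}

\begin{proof}
Fix $K$ and all the sets $F_i$. They are independent of $X$, so fixing the $F_i$ can only increase $I_j$ on average. Extend the bits $X_j$, $j\in K$, to an auxiliary graph with fresh randomness, and sample its messages $Z$. Let $M^*$ be a fresh message of $u$ for $(X\cap U)\cup\{o_R\}$. Put
\[
O=X\sm K,\qquad T=(X\cap K\cap P,\;M^*).
\]
Then $O$ is independent of the auxiliary graph and its messages, and $\ent(T)\le|P|+s$.

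Order $K\cap U$ so that each $(K\cap U)\sm R_i$ is an initial segment, and let $\xi_{<j}$ refer to this order. The count $t_j$ is determined by the answers of the runs with $j\in R_i$, and these runs come first. By the chain rule,
\[
\I(X_j;t_j)\le\I(X_j;Z,\xi_{<j})+\I(\xi_j;T\mid O,Z,\xi_{<j})+\sum_{i:\,j\in R_i}\I(\xi_j;c_i\mid O,Z,\xi_{<j},T,c_{<i}).
\]
Sum this over $j\in K\cap U$. The $\xi_j$ are independent, so the first terms sum to at most $\delta(K)$. By the chain rule the second terms sum to at most $\ent(T)$, and the third terms sum to
\[
\sum_{i\le m}\I(\xi_{K\cap R_i};c_i\mid\Psi_i),\qquad\text{where }\Psi_i=\left(O,\,Z,\,\xi_{(K\cap U)\sm R_i},\,T,\,c_{<i}\right).
\]
Let $C_L$ and $C_R$ be the messages of the left and right parts in run $i$. Given $X$, they are independent of each other and of $(\xi_K,\Psi_i)$. The answer $c_i$ is computed from them with fresh coins. So the $i$-th term is at most
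\[
\I(X;C_L\mid\Psi_i)+\I(X;C_R\mid\Psi_i).
\]
We show that both summands are at most $\eta$. Note that $\Psi_i$ determines all bits of $X$ outside $K\cap R_i$, and that $K\cap R_i\subseteq F_i$.

\medskip\noindent\emph{The right part.} Let $J$ be the good set used in run $i$. In the right game for $J$, let $u$ play the strategy $U$, with $X_u=X\cap U$. Then $V_u=X\cap F_i\cap U$ is the set of right neighbors of $u$ in the run. We may take $Z_u=((X\cap U)\sm F_i,\,M^*)$, which is a function of $\Psi_i$.

The messages $C_R$ can be generated from $(M,Z_{-u})$. Indeed, $M$ holds the messages of $J$, and $Z_{-u}$ holds those of the decoys. The sets $X_w\sm J$ give the neighborhoods of the vertices in $W'\sm J$, and the remaining neighborhoods are fixed. By \eqref{eq:drop} and the goodness of $J$,
\[
\I(X;C_R\mid\Psi_i)\le\I(X;C_R\mid Z_u)\le\I(V_u;M,Z_{-u}\mid Z_u)\le\eta.
\]

\noindent\emph{The left part.} Fix the bits of $X$ outside $K\cap R_i$, and let the first block play the following strategy in the left game. The pairs in $A\times K$ and in $\{u\}\times(K\cap R_i)$ are random. For $j\in W$ outside $K\cap R_i$, the pair $(u,j)$ is an edge exactly when $j\in X\cap F_i$. All other pairs are non-edges. We realize the random pairs by those of the auxiliary graph, so that $V_1=X\cap F_i$.

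The variable $Z_1$ can be sampled from $\Psi_i$ with fresh coins. The vertices in $A$ and in $K\cap(R_i\cup P)$ have the same neighborhoods as in the auxiliary graph, so we take their messages from $Z$. Every other vertex of $W$ has a neighborhood determined by $\Psi_i$, so we draw its message anew.

The messages $C_L$ can be generated from $(M,Z_{-1})$, because in run $i$ the neighborhoods of $o_L$ and of the vertices in $A\cup P$ are now fixed. By \eqref{eq:drop} and Lemma~\ref{lm:setup}(i),
\[
\I(X;C_L\mid\Psi_i)=\I(X;C_L\mid\Psi_i,Z_1)\le\I(X;C_L\mid Z_1)\le\I(V_1;M,Z_{-1}\mid Z_1)\le\eta.
\]

Averaging, and using Lemma~\ref{lm:setup} and $m\le h/2$, we obtain
\[
\mathcal I\le20s/\eta+10\eta h+s+2\eta m\le401s/\kappa+0.55\kappa h<\kappa h.\qedhere
\]
\end{proof}

\subsection{The runs reveal much}

By \eqref{eq:load}, no element is a frequent answer on average over $X$ and $K$. For a particular $X$ and $K$, the runs could still keep naming the same few elements. The random sets $F_i$ prevent this, because a run sees too little of $X$ and $K$ to depend on them strongly.

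\begin{lemma}\label{lm:blur}
$\I(c_i;X,K)\le\ell$ for every $i$.
\end{lemma}

\begin{proof}
We drop the index $i$ and ignore the coordinates outside $R\cup P$, which are independent of the run. Let $\zeta_j=2X_j-1$ for $j\in F$, and $\zeta_j=0$ otherwise. The answer $c$ depends on $(X,K)$ only through $\zeta$, and $\ent(c)\le\log n$.

For all real $x$ we have $\expect[e^{x\zeta_j}]=1+\gamma(\cosh x-1)\le e^{x^2/L}$. For $|x|\ge L$ this holds because the left side is at most $e^{|x|}$. For $|x|\le L$ it holds because $\gamma(\cosh x-1)\le\gamma(x/L)^2\cosh L\le x^2/L^2$.

Condition on a value of $(c,\zeta_{<j})$, and let $y$ be the conditional mean of $\zeta_j$. By the variational formula for relative entropy, the conditional law of $\zeta_j$ has divergence at least $\max_x(xy-x^2/L)=Ly^2/4$ nats from its prior. The conditional mean of $2X_j-1$ is also $y$, so the conditional law of $X_j$ has divergence at most $y^2$ nats from its prior. Hence $\I(c,\zeta_{<j};X_j)\le(4/L)\,\I(c,\zeta_{<j};\zeta_j)$. Since $X_{<j}$ can be generated from $\zeta_{<j}$ with fresh coins,
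\[
\I(c;X)=\sum_j\I(c,X_{<j};X_j)\le\sum_j\I(c,\zeta_{<j};X_j)\le\frac4L\,\I(c;\zeta)\le\frac{4\log n}{L}.
\]
Next, we may write $K=B\cap F$, where $B$ contains each coordinate with probability $\beta$, independently of the other coordinates and of $(X,F,c)$. Apply the chain rule to the independent bits $\one_F(j)$. The bit $j$ is counted with probability $\beta$, and conditioning on all earlier bits only increases its term. Thus
\[
\I(c;K\mid X)\le\I(c;B\cap F\mid X,B)\le\beta\,\I(c;F\mid X)\le\frac{\log n}{L}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:much}
$\mathcal I\ge\kappa h$.
\end{lemma}

\begin{proof}
For $j\in U$ let $q_i(j)=\prob[c_i=j\mid X,K\sm\{j\}]$. Call the answer $c_i=j$ \emph{heavy} if $q_i(j)>\Lambda p_i(j)$. Consider the random variable $\log(q_i(c_i)/p_i(c_i))$, taken to be $0$ when $c_i=\bot$. Its expectation is the sum over $j$ of $p_i(j)$ times the divergence of the law of $(X,K\sm\{j\})$ given $c_i=j$ from its prior. By data processing and Lemma~\ref{lm:blur}, this is at most $\ell$. Its negative part has expectation at most $1$, since $x\log(1/x)\le1$. So $c_i$ is heavy with probability at most $(\ell+1)/\log\Lambda=0.01$.

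Given $c_i=j$, $X$ and $K\sm\{j\}$, we have $j\in K$ with probability $\beta$. Let $t'_j$ count the answers equal to $j$ that are not heavy. With all sums over $j\in K\cap U$, it follows that
\begin{equation}\label{eq:three}
\expect\sum_j t_j\le\beta m,\qquad
\expect\sum_j(t_j-t_j')\le0.01\beta m,\qquad
\expect\sum_jt_j(2X_j-1)\ge0.3\beta m.
\end{equation}
The last inequality uses $\prob[c_i\in X]\ge0.65$.

For $j\in K$, Bayes' rule gives $\prob[c_i=j\mid X,K]=q_i(j)\beta/\alpha=q_i(j)/\gamma$. Given $(X,K)$, the variable $t_j'$ is therefore a sum of independent indicators, and by \eqref{eq:load} its mean is at most $2\Lambda/\gamma=\tau/100$. For integers $x\ge0$ we have $\max\{x-\tau,0\}\le x(x-1)/\tau$. So the conditional expectation of $\max\{t_j'-\tau,0\}$ is at most $0.01$ times that of $t'_j$. Together with \eqref{eq:three}, this gives
\[
\expect\sum_{j\in K\cap U}\min\{t_j,\tau\}\,(2X_j-1)\ge0.28\beta m.
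\]
For fixed $K$, the $j$-th term lies in $[-\tau,\tau]$, and its mean would be zero if $X_j$ and $t_j$ were independent. By Pinsker's inequality its mean is at most $\tau\sqrt{2I_j}$. The Cauchy--Schwarz inequality now gives $0.28\beta m\le\tau\sqrt{2\alpha|U|\,\mathcal I}$. Since $m\ge|U|/3$, $|U|\ge h/4$ and $\alpha\le\beta$,
\[
\mathcal I\ge\frac{0.28^2\beta|U|}{18\tau^2}\ge\frac{\beta h}{1000\tau^2}=\kappa h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Lemmas~\ref{lm:little} and~\ref{lm:much} contradict each other. Hence $n<3hg+3=s^2\,2^{O(\sqrt{\log n})}$. An $\e$-sparsifier of a connected graph contains a spanning tree when $\e<1$, so the bound applies to sparsifiers as well.
\end{proof}

\section{Sketching with no randomness}\label{sec:det}

\subsection{Connectivity}

Fix a deterministic $s$-bit protocol, and let $M_v(N)$ be the message of $v$ for $N$. Choose two roots $o_1,o_2$ and a set $W$ of $h=40s$ further vertices. We call the remaining vertices \emph{rows}. Consider ordered partitions $W=J_1\cup J_2\cup Q_1\cup Q_2$.

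\begin{definition}
A row $v$ \emph{fits} the partition if there are nonempty sets $Y^v_i\subseteq J_i$ and sets $T^v_i\subseteq Q_i$, for $i=1,2$, such that
\[
M_v(\{o_i\}\cup T^v_i\cup Y^v_1)=M_v(\{o_i\}\cup T^v_i\cup Y^v_2)\qquad\text{for both }i=1\text{ and }i=2.
\]
\end{definition}

Thus a fitting row can hide one and the same switch among the vertices of either $Q_1$ or $Q_2$. This lets all rows share these two sets, whereas in \cite{RT26} each row needs a set of its own.

\begin{lemma}\label{lm:fit}
Every row fits at least half of the $4^h$ partitions.
\end{lemma}

\begin{proof}
Let $U\subseteq W$ have size $d=5s$. For $Y\subseteq U$, record the triple
\[
\big(M_v(\{o_1\}\cup Y),\;M_v(\{o_2\}\cup(U\sm Y)),\;|Y|\big).
\]
Since $4^s(d+1)<2^d$, two sets $Y\ne Y'$ have the same triple. Then $v$ fits every partition that puts $Y\sm Y'$ in $J_1$, $Y'\sm Y$ in $J_2$, $Y\cap Y'$ in $Q_1$ and $U\sm(Y\cup Y')$ in $Q_2$. These four sets serve as $Y_1^v$, $Y_2^v$, $T_1^v$ and $T_2^v$. So the partitions that $v$ does not fit shatter no set of size $d$. By Theorem~\ref{thm:km}, their fraction is at most $\prob[\mathrm{Bin}(8d,1/4)<d]$, which is below $1/2$ by Chebyshev's inequality.
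\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Suppose $n-h-2>2hs$. By Lemma~\ref{lm:fit}, some partition is fitted by a set $R$ of more than $hs$ rows. For $x,y\in\{1,2\}^R$ define a graph $G_{x,y}$. The root $o_i$ is joined to $J_i\cup Q_i$, and the rows outside $R$ are joined to $o_1$. A row $v\in R$ is joined to $\{o_{x_v}\}\cup T^v_{x_v}\cup Y^v_{y_v}$. This graph is connected if and only if $x\ne y$.

The messages of $J_1\cup J_2$ depend only on $y$ and have at most $hs$ bits in total. They therefore coincide for two distinct vectors $y$ and $y'$. The messages of all other vertices depend only on $x$, which for rows in $R$ is the definition of fitting. So the referee receives the same messages on the disconnected graph $G_{y,y}$ and the connected graph $G_{y,y'}$. Hence $n\le80s^2+40s+2$.
\end{proof}

\subsection{Streams with edge deletions}

In a stream, deterministic sparsifiers can take the place of the $k$-sample. The split into large and small cuts is then similar to the dense--sparse tradeoff of \cite{BEO22}.

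\begin{proof}[Proof of Theorem~\ref{thm:stream}]
We may assume $\e\le1/100$. If $m<1/\e^2$ we store the stream. Otherwise put $\delta=\e^{3/5}/m^{1/5}$ and $t=2\delta m/\e\ge1/\e^2$. The insertions and the deletions each form an insertion-only stream of a multigraph. We keep $\delta$-sparsifiers $H^+$ and $H^-$ of these two multigraphs. This can be done deterministically in $\tilde O(n/\delta^2)$ space, by Theorem~\ref{thm:bss} and the merge-and-reduce method \cite{McG14}. We also store a fixed table of the vectors $a_v$ from Lemma~\ref{lm:small}, and maintain the sums $y_u$. The total space is
\[
\tilde O\left(n/\delta^2+n\sqrt t/\e\right)=\tilde O\left(nm^{2/5}/\e^{6/5}\right).
\]
For every $S$, the difference $H^+(S)-H^-(S)$ is within $\delta m$ of $G(S)$. If it is at least $\delta m/\e$, we report it. Otherwise $G(S)\le t$, and we use \eqref{eq:sigma} and Lemma~\ref{lm:small} as in the proof of Theorem~\ref{thm:values}. In both cases the relative error is $O(\e)$.
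\end{proof}

\end{document}
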